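# A dichotomy for the parity of constraint satisfaction problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every finite constraint language on a finite domain, deciding whether an instance has an odd number of solutions is either in P or ⊕P-complete. A single algorithm, based on computation in finite groups, solves all the tractable cases.

## 1. Introduction

Let $\Gamma$ be a finite set of relations on a finite set $D$. The problem $\oplus\mathrm{CSP}(\Gamma)$ asks whether a given conjunction of $\Gamma$-constraints has an odd number of solutions.

The decision version was classified by Bulatov [2] and Zhuk [17], and exact counting by Bulatov [1] and Dyer and Richerby [6]. Neither classification determines the complexity of parity, because solutions can cancel in pairs.

**Previous results.** To my knowledge, the best results on parity are the following.

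- Faben [7] classified two-element domains.
- Bulatov and Kazeminia [4] classified undirected graphs, modulo every prime, proving a conjecture of Faben and Jerrum [8].
- Kazeminia and Bulatov [12] took up the general problem. They gave a parity algorithm under a Mal'tsev hypothesis, and identified automorphisms of powers of the template as an obstacle to hardness proofs.
- Bulatov and Kazeminia [5] classified parity for three-element domains and for 2-conservative languages, which are those that define every unary relation modulo 2.

**New result.** We remove all restrictions on the domain and the relations.

**Theorem 1.** *For every finite constraint language $\Gamma$ on a finite set, $\oplus\mathrm{CSP}(\Gamma)$ is in P or is ⊕P-complete under polynomial-time Turing reductions. More precisely, the polynomial-time algorithm of Section 3 either returns the correct parity or stalls. If it stalls on even one instance, then $\oplus\mathrm{CSP}(\Gamma)$ is ⊕P-complete.*

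We do not treat odd moduli, and we do not show that the criterion is decidable from $\Gamma$.

**Method.** Lagerkvist and Nordh [13] obtain reductions that preserve the number of solutions by starting from the relation that lists all $m$-ary polymorphisms. This is the *weak base* of Schnoor and Schnoor [15], and it is definable without quantifiers. They then show that the auxiliary coordinates are uniquely determined.

We use the same relation in one step, to turn a stalled instance into a reduction. Their distinction between determined and fictitious arguments has an analogue in Proposition 8. We also use Lovász's counting method [14], the automorphic polynomials and consistent permutations of [5], and Gram matrix arguments in the style of Bulatov and Grohe [3].

## 2. Preliminaries

A *structure* $H$ has finitely many finite sorts $H_v$ and finitely many relations $R\subseteq H_{v_1}\times\dots\times H_{v_r}$, with $r\ge1$. Homomorphisms respect sorts, and powers are taken sort by sort. A *polymorphism* is a homomorphism $H^n\to H$.

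An *instance* over $H$ is a structure $X$ of the same signature, and its *solutions* are the homomorphisms $X\to H$. This defines $\oplus\mathrm{CSP}(H)$. A *gadget* is an instance with a tuple of root variables. We write $w(t)$ for its number of solutions with root value $t$.

A *local automorphism* is a polymorphism $h(x,y_1,\dots,y_m)$ such that $h(\cdot,\bar y)$ is a permutation for every sort and every $\bar y$. For fixed $m\ge0$ these form a group, namely the automorphisms of $H^{1+m}$ that fix the last $m$ coordinates. An element of order two is a *local involution*. An example is $x+y_1+y_2$ for linear equations modulo 2.

**Theorem 2.** *Let $H$ have nonempty sorts, at least one of size greater than one. If $H$ has no local involution, then $\oplus\mathrm{CSP}(H)$ is ⊕P-hard.*

We need four standard forms of Lovász's argument (compare [14, 8, 12]).

**Lemma 3.** *Let $M$ be a structure, and let $t,t'$ be tuples with the same sorts.*

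**(a)** *Label the elements of $M$. Suppose that every gadget with labelled variables has equally many label-preserving solutions with roots $t$ and $t'$. Then a label-preserving automorphism sends $t$ to $t'$.*

**(b)** *If $|\mathrm{Aut}(M,t)|$ is odd, then some quotient of $(M,t)$, viewed as a gadget, has $w(t)$ odd. If also $|\mathrm{Aut}(M',t')|$ is odd for a structure $M'$, and all gadget counts in $(M,t)$ and $(M',t')$ agree modulo 2, then $(M,t)\cong(M',t')$.*

**(c)** *If $|\mathrm{Aut}(M)|$ is odd, then adding all singleton unary relations to $M$ gives a problem Turing reducible to $\oplus\mathrm{CSP}(M)$.*

**(d)** *Let $\bar p$ list a sort containing $a,b$. Suppose that $w(a,b)=w(b,a)$ for every two-root gadget whose count is positive on the diagonal of this sort. Then some local automorphism $h$ has $h(\cdot,\bar p)$ interchanging $a$ and $b$.*

*Proof.* By Möbius inversion over partitions, the number of injective homomorphisms out of $(M,t)$ is a fixed integer combination of the numbers of homomorphisms out of its quotients. The same holds with labels. An injective endomorphism of a finite structure is an automorphism. This proves (a) and (b), where in (b) we obtain injective homomorphisms in both directions.

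For (c), we may assume that no variable is pinned to two values. Attach a copy of $M$ to the instance, and identify each pinned variable with its value in the copy. The number of solutions injective on the copy is $|\mathrm{Aut}(M)|$ times the desired number. Möbius inversion computes its parity with boundedly many queries.

For (d), apply (a) to $M^{1+m}$, labelled by its last $m$ coordinates, with $t=((a,\bar p),(b,\bar p))$ and $t'=((b,\bar p),(a,\bar p))$. Both counts vanish unless the labels supply solutions with every diagonal root value. In that case they are $w(a,b)$ and $w(b,a)$. ∎

## 3. The algorithm

Assume $|D|\ge2$. An input instance defines a structure $H$ with one sort $H_v=D$ for each variable and one relation for each constraint. A *section* is a choice of one element of each sort that satisfies all the relations. Thus the sections are the solutions of the input. The algorithm shrinks the sorts and restricts the relations accordingly.

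A *group system* is a structure $\mathcal B$ of this signature whose sorts are groups and whose relations are subgroups of the corresponding products. Its sections form a group. For bounded group orders and arities, generators of this group can be computed in polynomial time [10, 9]: imposing the constraints one at a time gives a subgroup chain with bounded indices and easy membership tests.

We use two group systems.

1. The first has sorts $\mathrm{Sym}(H_v)$, and its relations are the setwise stabilisers of the relations of $H$. Its sections form $\mathrm{Aut}(H)$.
2. Let $\mathcal V$ be the variety of groups generated by $\mathrm{Sym}(D)$. For a finite set $S$, the free group $F(S)$ in $\mathcal V$ is finite. The second system has sorts $F(H_v)$, and its relations are the subgroups generated by the relations of $H$. We call its sections *pseudo-solutions*.

The algorithm applies the following rules for as long as possible.

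> **Rule 1.** If $\mathrm{Aut}(H)$ contains an involution, find one and restrict every sort to its fixed points.
>
> **Rule 2.** If $a\in H_v$ and no pseudo-solution takes the value $a$ at $v$, delete $a$.

If a sort becomes empty, it outputs "even". If no rule applies and all sorts are singletons, it outputs "odd". Otherwise, when no rule applies, it *stalls*.

Both rules take polynomial time. For Rule 1, the group has even order exactly when its projection to some $\mathrm{Sym}(H_v)$ does. We can then lift an element of even order and take a suitable power. Every application of a rule deletes an element.

Rule 1 removes sections in pairs. Rule 2 removes none, since every section is a pseudo-solution. If the sorts are nonempty and Rule 2 does not apply, then every relation is nonempty. So singleton sorts give exactly one section, and the output is always correct.

**Lemma 4.** *Suppose that Rule 2 does not apply to $H$. Let $\mathcal B$ be a group system with groups in $\mathcal V$, and let $\varphi:H^m\to\mathcal B$ be a homomorphism. For every $v$ and every $\bar y\in H_v^m$, some section of $\mathcal B$ takes the value $\varphi(\bar y)$ at $v$.*

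*Proof.* For $\lambda\in F(S)$ and $\mu\in F(S')$, define $\lambda\otimes\mu\in F(S\times S')$ as follows. In the word $\lambda$, replace each letter $x$ by the word $\mu$ with its letters $y$ renamed $(x,y)$. This operation commutes with maps of $S$ and of $S'$, and on generators $x\otimes y=(x,y)$.

Choose pseudo-solutions $\lambda^i$ with $\lambda^i_v=y_i$. For each sort $u$ put $\lambda_u=\lambda^1_u\otimes\dots\otimes\lambda^m_u\in F(H_u^m)$. On the scope of a relation $R$, each $\lambda^i$ consists of the coordinate images of an element of $F(R)$. Hence $\lambda$ consists there of the coordinate images of an element of $F(R^m)$. Extending $\varphi$ to the free groups and applying it to $\lambda$ gives the required section. ∎

**Proof of Theorem 1 from Theorem 2.** Membership in ⊕P is clear. Suppose that a run passes through $H_0,H_1,\dots,H_n=H$ and stalls.

A local involution $h$ of $H$ would give a homomorphism $\bar y\mapsto h(\cdot,\bar y)$ into the first group system. By Lemma 4, $\mathrm{Aut}(H)$ would have even order, and Rule 1 would apply. So $H$ has no local involution.

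Choose $m\ge1$ at least as large as the size of every relation of $H$. Let $H^*$ have the same sorts as $H$ and the single relation $\mathrm{Hom}(H^m,H)$, with coordinates indexed by the elements of $H^m$. Each relation $R$ of $H$ is a projection of this relation, onto the columns of a list of $m$ tuples exhausting $R$. So polymorphisms of $H^*$ are polymorphisms of $H$. By Theorem 2, $\oplus\mathrm{CSP}(H^*)$ is ⊕P-hard.

Take an instance over $H^*$. Remove its isolated variables, which contribute a known factor. Replace each constraint by the constraints of $H^m$ on its scope. This gives an instance $X$ over $H$ with the same solutions, in which every variable lies in the image of a homomorphism $H^m\to X$.

We claim that $|\mathrm{Hom}(X,H_j)|$ has the same parity for all $j$. At a Rule 1 step, the involution acts on $\mathrm{Hom}(X,H_j)$ with fixed set $\mathrm{Hom}(X,H_{j+1})$. Now consider a Rule 2 step that deletes $a$ from sort $v$. If a solution $X\to H_j$ used $a$, then $a$ would lie in the image of a homomorphism $H^m\to H_j$. Lemma 4 would then give a pseudo-solution of $H_j$ with value $a$ at $v$, a contradiction. This proves the claim.

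Forgetting sorts makes $X$ an instance of $\Gamma$ with solution set $\mathrm{Hom}(X,H_0)$. Hence $\oplus\mathrm{CSP}(H^*)$ reduces to $\oplus\mathrm{CSP}(\Gamma)$. ∎

The rest of the paper proves Theorem 2, and **$H$ now denotes a structure satisfying its hypotheses**.

To make several gadget counts odd at once, one would like to apply Lemma 3(b) to a power of $H$. But powers may have many involutions. Sections 4–7 construct substructures of powers that have the same counts modulo 2 and whose automorphisms we can control. Section 8 uses them to count independent sets.

## 4. Automorphisms of powers

Put $G_s=\mathrm{Aut}(H^s)$. Make each sort an algebra whose basic operations are the components of all elements of all the groups $G_s$. *Terms* are terms in these operations, so they are polymorphisms of $H$.

An *object* is an algebra obtained from the sorts by finite products, nonempty subalgebras and quotients. Identities that hold on the sorts hold on all objects. In particular, $G_s$ acts on $P^s$ for every object $P$, compatibly with homomorphisms. A nonempty subset of an object is a subalgebra exactly when all its powers are invariant.

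A *weight* on $P$ is a function $w:P\to\mathbb R_{\ge0}$ such that $w^{\otimes s}(\bar x)=\prod_i w(x_i)$ is $G_s$-invariant for every $s$. The following facts are immediate from this definition.

- Indicators of subalgebras are weights, and nonempty supports of weights are subalgebras.
- Weights are closed under products, pullback along homomorphisms, and summation over the fibres of homomorphisms.
- In particular, gadget counts and matrix products of weights are weights.

We view a weight on $P\times Y$ as a matrix, and call it *full* if it has no zero row. Two rows *overlap* if their supports meet. Proportionality of the rows of a full weight is a congruence on $P$. Indeed, tensor products of nonzero rows are proportional exactly when their factors are.

For a finite set $\mathcal S$ of objects, let $N(\mathcal S)=(N_s)_s$, where $N_s\le G_s$ consists of the elements acting trivially on $P^s$ for all $P\in\mathcal S$. An object is *$N$-inert* if every $N_s$ acts trivially on its $s$th power.

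Inertness is preserved by products, subalgebras and quotients. So each object $P$ has a least congruence $\alpha^N_P$ with inert quotient, and homomorphisms preserve these congruences.

**Lemma 5.** *Let $N=N(\mathcal S)$ and $a,b\in P$. The following are equivalent.*

1. *$(a,b)\in\alpha^N_P$.*
2. *Rows $a,b$ are proportional in every full weight on $P\times Z$ with $Z$ inert.*
3. *The same holds whenever $Z$ is a product of members of $\mathcal S$.*
4. *For some $m$ and $\bar p\in P^m$, some $\sigma\in N_{2+m}$ fixes the last $m$ coordinates and sends $(a,b,\bar p)$ to $(b,a,\bar p)$.*

*Proof.* (1)⇒(2). An element $\sigma\in N_s$ fixes every column index of $w^{\otimes s}$, so rows $\bar x$ and $\sigma\bar x$ are equal. Hence the quotient of $P$ by proportionality of rows is inert.

(2)⇒(3) and (4)⇒(1) are immediate.

(3)⇒(4). Form a structure $E$ by adding $P$ and the members of $\mathcal S$ to $H$ as new sorts. Each is a quotient of a subalgebra of a product of old sorts, and we add the graph of the quotient map as a relation. An automorphism of $E^n$ restricts to some $\sigma\in G_n$ and acts on the new sorts as $\sigma$ does.

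Let $\bar p$ list $P$. Label each element of $E^{2+m}$ by itself if its sort comes from $\mathcal S$, and otherwise by its last $m$ coordinates. Compare the roots $(a,b,\bar p)$ and $(b,a,\bar p)$ in a labelled gadget.

Both counts vanish unless the labels supply solutions with every root value in $P$. In that case, let $w(x,z)$ count the solutions in $E$ with root $x$ and with values $z$ on the variables whose sorts come from $\mathcal S$. This is a full weight. The two counts have the form $w(a,z_1)w(b,z_2)$ and $w(b,z_1)w(a,z_2)$, so they agree by (3). Apply Lemma 3(a). ∎

Call $N$ *light* if every strictly positive weight on every object $P$ is constant on the classes of $\alpha^N_P$.

A *polynomial* of $H_v$ is a term with all arguments but one fixed to constants. It acts on each reflexive subalgebra $R\le H_v^2$, with the constants placed on the diagonal.

**Lemma 6.** *Let $N$ be light, let $\varphi$ be a polynomial of $H_v$, and let $K\subseteq H_v$. Suppose that $(\varphi(r),r)\in\alpha^N_R$ for every reflexive $R\le H_v^2$ and every $r\in R\cap K^2$. Then $\varphi$ is injective on $K$.*

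*Proof.* Suppose $\varphi(a)=\varphi(b)=c$ for distinct $a,b\in K$. Let $w$ be any weight on $H_v^2$ that is positive on the diagonal. Lightness, applied to the support of $w$, shows that every nonzero value of $w$ on $\{a,b\}^2$ equals $w(c,c)$.

If $w(a,b)$ or $w(b,a)$ is nonzero, then rows $a,b$ overlap. The four entries of $ww^{\mathsf T}$ on $\{a,b\}^2$ are then positive, and hence equal by the same observation. So rows $a,b$ of $w$ are equal, and its four entries are positive and equal too.

Thus $w(a,b)=w(b,a)$ in all cases. Lemma 3(d) gives a local automorphism of even order, a contradiction. ∎

The family $N(\varnothing)$ is not light. It contains the coordinate transposition, so its inert objects are singletons, and Lemma 6 would make constant maps injective.

Let $\mathcal O$ be the finite set of quotients of subalgebras of single sorts. The family $N(\mathcal O)$ is trivial, and hence light. We now fix:

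- a maximal $\mathcal S\subseteq\mathcal O$ such that $N=N(\mathcal S)$ is not light;
- a smallest object $Q\in\mathcal O\setminus\mathcal S$;
- the family $N'=N(\mathcal S\cup\{Q\})$, which is light.

From now on, **inert** means $N$-inert and **visible** means $N'$-inert. We write $\alpha$ for $\alpha^N$, and $\overline P=P/\alpha^{N'}_P$ for the largest visible quotient of $P$.

By maximality, $\mathcal S$ contains every inert member of $\mathcal O$. So $Q$ is not inert, but its proper subalgebras and proper quotients are. Put $\nu=\alpha_Q$. Then $\nu$ is not equality, and **the only congruences of $Q$ contained in $\nu$ are equality and $\nu$**.

For terms, write $\varphi\equiv\psi$ if they agree on all visible objects. Let $T_n$ be the finite algebra of $n$-ary term operations on the sorts. Then $\overline{T_n}$ is the free visible object on $n$ generators.

**Corollary 7.**

**(a)** *Every term $\varphi(x,\bar y)\equiv x$ is a local automorphism of $H$.*

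**(b)** *The tuples $(\Phi_1,\dots,\Phi_s)$ of term operations in $\bar x,\bar y$ with $\Phi_i\equiv x_i$ form a group of odd order under composition in $\bar x$.*

**(c)** *Each visible $P$ has a full weight on $P\times(Z\times Q^n)$, for some inert $Z$ and some $n$, whose rows are pairwise non-proportional.*

*Proof.* Part (a) is Lemma 6 applied to $N'$.

For (b), part (a) shows that the possible $\Phi_i$ form a group of local automorphisms, so their number is odd. The tuples therefore form a monoid of odd size. Suppose that the first $i-1$ components of $\Phi$ are $x_1,\dots,x_{i-1}$. The tuple $h=(x_1,\dots,x_{i-1},\Phi_i,x_{i+1},\dots,x_s)$ is invertible, and the first $i$ components of $\Phi h^{-1}$ are $x_1,\dots,x_i$. Repeating this shows that every tuple is invertible.

For (c), Lemma 5 applied to $N'$ separates each pair of distinct elements by such a weight. Take the row-wise tensor product of these weights. ∎

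## 5. Coordinates on the classes of $\alpha$

**Proposition 8.** *Some full weight on some $Q\times Y$ has two $\nu$-related rows that overlap but are not proportional.*

*Proof.* Suppose not. We will construct a local involution. A *cell* of $Q^n$ is a product of $\nu$-classes.

**Step 1.** *Let $R\le Y\times Q^n$ project onto each of the $n$ factors $Q$, and let $C$ be a cell. Then all nonempty sets $\{\bar q\in C:(y,\bar q)\in R\}$ have the same size.*

For $n=1$, view the indicator of $R$ as a matrix with rows indexed by $Q$. The congruence "$\nu$-related with equal rows" is either $\nu$ or equality. In the first case each set has size $|C|$. In the second case distinct $\nu$-related rows are disjoint, so each set has size 1. Thus the last argument is either free within its class or uniquely determined.

For general $n$, append the cell to $y$ and choose $q_1,\dots,q_n$ in turn. By the case $n=1$, applied to projections of this relation, the number of choices at each stage depends only on $C$.

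**Step 2.** *Let $W$ be a weight on $Y\times Q^n$ whose support projects onto each factor $Q$. Restricted to a cell, any two rows are proportional or disjoint.*

Let $R$ consist of the triples $(y,y',\bar q)$ such that $\bar q$ maximises $W(y,\cdot)/W(y',\cdot)$ among the points of its cell where both rows are positive. The power $R^s$ has the same description in terms of $W^{\otimes s}$, so $R$ is a subalgebra. For $y=y'$, the maximising set is the whole support of that row in the cell.

If two rows overlap in a cell, Step 1 shows that their maximising set there is as large as either support. So the supports coincide and the ratio is constant.

**Step 3.** *If $S$ is visible and $f:S\to Q$ is a surjective homomorphism, then $|f^{-1}(a)|$ is constant on each $\nu$-class.*

Take a weight $w(x;z,\bar q)$ for $S$ from Corollary 7(c), and modify it as follows.

- Add a first coordinate $q_1=f(x)$.
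- Move into $z$ every $Q$-coordinate whose values on the support form a proper, and hence inert, subalgebra.
- Append to $z$ the $\alpha$-class of $x$ and the cell of $\bar q$.

The rows remain pairwise non-proportional. We claim that they are disjoint.

Suppose that rows $x,x'$ overlap at a column $c_0$. Then $x\mathrel\alpha x'$, so their marginals on $z$ are proportional by Lemma 5. Fix $z$ in the support of these marginals. Choose columns $c=(z,\bar q)$ and $c'=(z,\bar q')$ with $w(x,c)>0$ and $w(x',c')>0$.

Apply Step 2 to $W=w^{\mathsf T}w$, absorbing $z$ into the row index. The submatrix of $W$ formed by the columns with this value of $z$ has proportional or disjoint rows, and hence proportional or disjoint columns. Its columns $c,c'$ overlap at $c_0$, so they are proportional. Since $\ker W=\ker w$, columns $c,c'$ of $w$ are proportional too.

Thus rows $x,x'$ overlap on the columns with this value of $z$. By Step 2 they are proportional there, and their ratio is the ratio of the marginals. This holds for every $z$, so the whole rows are proportional and $x=x'$. The claim follows.

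Now fix an $\alpha$-class $B$ of $S$ and a value $z$ that occurs with it. By Lemma 5 and Step 1, every $x\in B$ occurs with $z$ and the same number $n_1>0$ of tuples $\bar q$. Next project the support of $w$ to $(z,\bar q)$. For the same reasons, each $a$ in the $\nu$-class containing $f(B)$ occurs as $q_1$ in the same number $n_2$ of tuples with this $z$.

Since the rows are disjoint, $|B\cap f^{-1}(a)|=n_2/n_1$ for all these $a$. Summing over $B$ completes the step.

**Step 4.** Put $n=|Q|+1$. Let $E$ be the structure with sorts $Q$ and $\overline{T_n}$ and one relation, consisting of the tables of the $n$-ary term operations on these two sorts. Every $n$-ary polymorphism of $E$ is a term operation, as one sees by applying it to the tables of the projections.

Fix distinct $a\mathrel\nu b$. Consider a gadget over $E$ with two roots of sort $Q$, whose count $w$ is positive on the diagonal. Let $w_0$ be $w$ multiplied by the indicator of $\nu$. The solutions with $\nu$-related roots form a visible object. By Step 3, the row sums and the column sums of $w_0$ are constant on each $\nu$-class.

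Proportionality of the rows of $w_0$ is either $\nu$ or equality. In the first case each block has rank one, and so is constant. In the second case the rows are disjoint, so $w_0$ is diagonal. In both cases $w(a,b)=w(b,a)$.

By Lemma 3(d), some term $h$ is a local automorphism of $E$ with $h(\cdot,\bar p)$ interchanging $a$ and $b$. Some iterate of $h$ is the first projection on $\overline{T_n}$, so that iterate is $\equiv x$. By Corollary 7(a), the iterate is a local automorphism of $H$, and therefore so is $h$. Its action on $Q^n$ has a 2-cycle, so its order is even. This is a contradiction. ∎

A bijection between products of sets is *monomial* if it permutes the coordinates and applies a bijection to each. We use the Sabidussi–Vizing factorisation theorem and the accompanying description of isomorphisms [11, Chapter 6]:

> Every finite connected graph is a Cartesian product of prime graphs, and every isomorphism between two such products of connected primes is monomial.

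**Proposition 9.** *Each $\alpha$-class of each visible object $P$ can be identified with a product $\prod_\kappa K_\kappa$, possibly empty and with all $|K_\kappa|\ge2$, so that every $\sigma\in G_s$ is monomial on every product of $s$ classes of $P$.*

*Proof.* Take $w$ from Proposition 8. The congruence "$\nu$-related with proportional rows" is not $\nu$, so it is equality.

Let $M_0$ be $ww^{\mathsf T}$ multiplied by the indicator of $\nu$. The transitive closure of its support is a congruence contained in $\nu$ and different from equality, so it is $\nu$. Hence some matrix power $M$ of $M_0$ has support exactly $\nu$. Each block of $M_0$ is a Gram matrix, so $\ker M=\ker M_0$, and the rows of $M$ are pairwise non-proportional.

Put $\ell=|Q|$. The $\ell$th tensor powers of these rows are linearly independent. Indeed, a product of $\ell$ linear forms can be chosen to vanish on all rows but a given one.

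Now take a weight $w_P$ from Corollary 7(c), and define
$$w'(x;z,(q'_{ij}))=\sum_{\bar q}w_P(x;z,\bar q)\prod_{i=1}^n\prod_{j=1}^{\ell}M(q_i,q'_{ij}).$$
We have applied an injective linear map to the rows, so they remain pairwise non-proportional. The support of row $x$ depends only on the support of the marginal of $w_P(x;\cdot)$ on $Z\times(Q/\nu)^n$. By Lemma 5, $\alpha$-related rows of $w'$ therefore have equal supports.

Put $W=w'w'^{\mathsf T}$. On each $\alpha$-class, the symmetric function
$$\delta(x,x')=\log\frac{W(x,x)W(x',x')}{W(x,x')^2}$$
is finite, and it is positive for $x\ne x'$ by Cauchy–Schwarz. Every $\sigma\in G_s$ maps products of classes onto products of classes, preserving $\sum_i\delta(x_i,x_i')$.

Replace $\delta$ by its shortest-path metric. Join two distinct points when no third point lies between them in this metric. This gives a connected graph on each class. On a product of classes, the same construction gives the Cartesian product of these graphs. So $\sigma$ is an isomorphism of Cartesian products, and the prime factorisations supply the coordinates. ∎

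## 6. Splitting off a factor

Since $N$ is not light, some strictly positive weight $w$ has $w(a)\ne w(b)$ with $a\mathrel\alpha b$. Since $N'$ is light, $w$ descends to the largest visible quotient. So we may assume that its object is visible.

Fix $\sigma\in N_{2+m}$ and $\bar p$ as in Lemma 5(4), and let $B_0$ be the class of $a$. The monomial map $\sigma(\cdot,\cdot,\bar p)$ on $B_0\times B_0$ carries some coordinate of the second factor into the first. Otherwise it would be a pair of permutations $(g_1,g_2)$. Invariance would give $w\circ g_1=\lambda w$ on $B_0$, and necessarily $\lambda=1$. This contradicts $g_1(a)=b$.

A *context* for an object $P$ is a tuple $c=(y,\bar y)\in P^{1+m}$. Let $P$ be visible, let $B$ be an $\alpha$-class, and let $B_y$ be the class of $y$. Since $\sigma\in N_{2+m}$, the map $\sigma(\cdot,\cdot,\bar y)$ is a monomial permutation of $B\times B_y$.

Call $(P,c,B,\kappa)$ a *node* if this map carries coordinate $\kappa$ of $B_y$ into $B$. Identify the receiving coordinate with $K_\kappa$ through the given bijection, and write $x\langle\kappa\rangle$ for its value at $x\in B$. We have just shown that nodes exist.

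We need an elementary fact about a nonempty subset of a product. The sets of coordinates that split off as direct factors are closed under complement and intersection. We call the minimal nonempty ones *components*. Monomial bijections map components to components.

Let $R\le P_1\times\dots\times P_k$, with all $P_i$ visible. Let $(r,\bar r)$ be a context for $R$; it induces contexts for the $P_i$. A *piece* of $R$ is a nonempty intersection of $R$ with a product of $\alpha$-classes. Let $R_0$ be the piece containing $r$, and let $R_C$ be its projection to a component $C$.

For any piece $R'$, the map $\sigma(\cdot,\cdot,\bar r)$ permutes $R'\times R_0$ monomially. It therefore sends $C$ either to a component of $R_0$ or to a component of $R'$. Hence:

> $(*)$ Either no coordinate of $C$ gives a node for the classes of $R'$, or all do. In the latter case they form a component of $R'$, and the projection of $R'$ to it is $R_C$.

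In the latter case, join all these nodes to each other. Do this for all $R$, contexts, pieces and components. Choose one connected component of the resulting graph, and call its nodes *active*. In a given context, let $A(x)$ be the set of $\kappa$ that are active for the class of $x$.

Define two operations on every visible object, in every context $(y,\bar y)$:

- $e_0(x)$ replaces $x\langle\kappa\rangle$ by the coordinate $y_\kappa$ of $y$, for all $\kappa\in A(x)$.
- $q(x,x',z)$ replaces $x\langle\kappa\rangle$ by $x'\langle\kappa\rangle$, for all $\kappa\in A(x)\cap A(x')\cap A(z)$.

Both leave the class and the other coordinates of $x$ unchanged.

By $(*)$, these operations replace whole components by members of the corresponding $R_C$. So, with the context counted among their arguments, they preserve every $R$ as above. In particular, they commute with homomorphisms of visible objects. Evaluating them on the free generators of $\overline{T_n}$, for the appropriate $n$, shows that they are given by terms. Fix such terms, and put $d_0(x,x')=q(x,x',x')$.

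**From now on every term has $1+m$ additional context arguments, which we suppress.** A term is *idempotent* if $\varphi(x,\dots,x)=x$ on all sorts and in all contexts.

**Lemma 10.** *For each idempotent term $\varphi(x_1,\dots,x_s)$ there is an index $j$ such that, in every visible object and context, $e_0(x_1)=\dots=e_0(x_s)$ implies $\varphi(\bar x)=x_j$.*

*Proof.* By Proposition 9 and induction on terms, on a product of classes each output coordinate is a bijective function of one coordinate of one argument. On $B^s$, idempotence forces each output coordinate to equal the same coordinate of one of $x_1,\dots,x_s$. This assigns an index to every node.

Apply $\varphi$ to tuples of a piece $R'$ that differ only on a component $C$ as in $(*)$. It follows that $R_C$ is the product of its projections to the sets of coordinates with equal index. Since $C$ is a component, the index is constant on $C$. It is therefore the same for all active nodes. On the remaining coordinates, the $x_i$ agree by hypothesis. ∎

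The next lemma gives identities that hold on $H$ itself.

**Lemma 11.** *There are terms $e\equiv e_0$ and $d\equiv d_0$ such that, on every sort and in every context,*
$$e(e(x))=e(x),\qquad e(d(x,x'))=e(x),\qquad d(x,x')=x'\ \text{ if }e(x)=e(x').$$
*Moreover, the following maps are bijections, for every $z$:*
$$(x,x')\mapsto(d(x,x'),d(x',x)),\qquad (x,x')\mapsto(q(x,x',z),q(x',x,z)).$$

*Proof.* Put $k=(\max_v|H_v|)!$, and let $e$ be the $k$th iterate of $e_0$. This gives the first identity.

For fixed $x,x'$, put $\beta(z)=d_0(z,d_0(x,x'))$ and $\psi(z)=e(\beta(z))$. On visible objects, $\psi(z)=e(z)$. By Lemma 6 for $N'$, the map $\psi$ permutes the image of $e$. Define
$$d_1(x,x')=\beta(\psi^{k-1}(e(x))).$$
Then $e(d_1(x,x'))=\psi^k(e(x))=e(x)$. Also $d_1\equiv d_0(e(x),d_0(x,x'))\equiv d_0$.

On visible objects, $d_1(x,x')=x'$ whenever $e(x)=e(x')$. By Lemma 6 again, $d_1(x,\cdot)$ permutes $\{x':e(x')=e(x)\}$. Let $d(x,\cdot)$ be its $k$th iterate. Then $d\equiv d_0$, and the other two identities hold.

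Both displayed maps square to the identity on visible objects. They are therefore bijective by Corollary 7(b). ∎

## 7. Fibre powers

Define a structure $J$ as follows.

- For each sort $v$ of $H$ and each context $c\in H_v^{1+m}$, it has a sort $(v,c)$, which is a copy of $H_v$.
- For each relation $R$ of $H$ and each context in $R^{1+m}$, it has a copy of $R$ on the corresponding sorts.
- It has all singleton unary relations.

By Lemma 3(c), $\oplus\mathrm{CSP}(J)$ reduces to $\oplus\mathrm{CSP}(H)$.

Terms act on the sort $(v,c)$ using the context $c$. Idempotent terms, including $d$, are polymorphisms of $J$.

Write $x\sim x'$ if $e(x)=e(x')$, and extend this pointwise to tuples and to solutions. We call the equivalence classes *fibres*. Let $J_s$ be the substructure of $J^s$ induced on the tuples with $x_1\sim\dots\sim x_s$. A solution in $J_s$ is an $s$-tuple of solutions in $J$ from one fibre.

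For a gadget over $J$, put $w[t]=\sum_{t'\sim t}w(t')$. When this is nonzero, put $\pi(t)=w(t)/w[t]$.

**Lemma 12.** *In every fibre of solutions whose root values are $\sim t$, the proportion with root $t$ is $\pi(t)$. If $t_1\sim\dots\sim t_s$, then the number of solutions in $J_s$ with root $(t_1,\dots,t_s)$ is congruent to $\prod_iw(t_i)$ modulo 2.*

*Proof.* Let $\mathcal K,\mathcal K'$ be two such fibres. By Lemma 11, the map $(f,f')\mapsto(d(f,f'),d(f',f))$ permutes $\mathcal K\times\mathcal K'$ and interchanges the two root values. So the root has the same distribution in both fibres.

Thus the vectors of root counts of these fibres are integer multiples $c_{\mathcal K}\,n(\cdot)$ of one primitive integer vector $n$. The two numbers in the statement are
$$\Big(\sum_{\mathcal K}c_{\mathcal K}^s\Big)\prod_i n(t_i)\qquad\text{and}\qquad\Big(\sum_{\mathcal K}c_{\mathcal K}\Big)^s\prod_i n(t_i).$$
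They agree modulo 2. If there is no such fibre, both numbers are zero. ∎

**Lemma 13.** *Let $p:J_s\to J$ be a homomorphism.*

**(a)** *For each element $u$ of $J_s$, the map $d(u_1,\cdot)$ is a bijection from the fibre of $p(u)$ to the fibre of $u_1$.*

**(b)** *Let $\bar f$ be a solution of a gadget in $J_s$, with root $\bar t$. The fibres of the solutions $f_1$ and $p(\bar f)$ have equal size, and $\pi(t)=\pi(d(t_1,t))$ for all $t\sim p(\bar t)$.*

*Proof.* Extend $p$ to all tuples by $p^+(\bar x)=p(x_1,d(x_1,x_2),\dots,d(x_1,x_s))$. With its context arguments, this is a polymorphism of $H$. It is idempotent because $p$ preserves the singleton relations. By Lemma 11,
$$\Theta(x,x',\bar x,c)=\big(q(x,x',p^+(\bar x)),\ q(x',x,p^+(\bar x)),\ \bar x,\ c\big)$$
is an automorphism of a power of $H$.

Let $u$ have sort $(v,c)$, and put $z=u_1$ and $z'=p(u)$. Take a reflexive $R\le H_v^2$, and map $H_v$ into $\overline R$ through the diagonal. In $\overline R$, all the $u_i$ lie in the $\alpha$-class of $z$, since $e$ preserves classes.

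By Proposition 9, $\Theta$ is monomial on products of classes of $\overline R$. It fixes its arguments $\bar x$. So its first two outputs do not change when $\bar x=u$ is replaced by $(z,\dots,z)$. Hence
$$q(x,x',z')=q(x,x',z)\qquad\text{for all }x,x'\in\overline R.$$

Letting $x,x'$ range over the class of $z$, and then over the class of $z'$, gives $A(z)=A(z')$. Consequently $d(z,d(z',r))=r$ in $\overline R$ whenever $e(r)=e(z)$.

This holds for every $R$. By Lemma 6, $d(z',\cdot)$ is injective on the fibre of $z$. Symmetrically, $d(z,\cdot)$ is injective on the fibre of $z'$. This proves (a).

For (b), the maps $d(f_1,\cdot)$ and $d(p(\bar f),\cdot)$ are now injections in both directions between the two fibres of solutions. So the first is a bijection, and it acts on root values by the bijection $d(t_1,\cdot)$. ∎

**Lemma 14.** *For each $g\in\mathrm{Aut}(J_s)$ and each $i$, there are an idempotent term $\Phi_i$ and an index $j$ such that $\Phi_i\equiv x_j$ and $g(u)_i=\Phi_i(u)$ throughout $J_s$.*

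*Proof.* By permuting the output coordinates, we may assume $i=1$.

Consider a gadget over $J$ and root values $t_1\sim\dots\sim t_s$ with all $w(t_i)>0$. By Lemma 12, there is a solution in $J_s$ with root $\bar t$. Put $\bar t'=g(\bar t)$.

Give each solution $\bar f$ in $J_s$ the mass $|\mathcal K|^{1-s}$, where $\mathcal K$ is the fibre containing its entries. By Lemma 13(b), with $p(u)=g(u)_1$, the automorphism $g$ preserves mass. Comparing the total masses at the roots $\bar t$ and $\bar t'$ gives
$$w(t_1)\prod_{i\ge2}\pi(t_i)=w(t_1')\prod_{i\ge2}\pi(t_i').$$
Lemma 13(b) also gives $\pi(t_i')=\pi(d(t_1,t_i'))$. Multiplying by $w[t_1]^{s-1}$, we obtain
$$\prod_iw(t_i)=w(t_1')\prod_{i\ge2}w(d(t_1,t_i')).\tag{1}$$

Now label $H^s\times H^s\times H^{1+m}$ by its last two factors. Consider the two tuples whose entries are, respectively,
$$(u,u,c)\qquad\text{and}\qquad\big((g(u)_1,\,d(u_1,g(u)_2),\dots,d(u_1,g(u)_s)),\,u,\,c\big),$$
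where $u$ runs through all elements of all sorts $(v,c)$ of $J_s$.

Suppose a labelled gadget has a nonzero count at either tuple. Its $c$-labels make it a gadget over $J$, and its $u$-labels show that all $w(t_i)$ are positive. Its two counts are then the two sides of (1).

By Lemma 3(a), an automorphism maps the first tuple to the second. Its first component gives a term $\varphi$ with $\varphi(u)=g(u)_1$ on $J_s$. This term is idempotent, since the singleton relations force $g$ to fix the diagonal.

Take $j$ from Lemma 10, and put $\Phi_1(\bar x)=\varphi(d(x_j,x_1),\dots,d(x_j,x_s))$. This term agrees with $\varphi$ on $J_s$, and $\Phi_1\equiv x_j$. ∎

## 8. Counting independent sets

**Lemma 15.** *Let $a\sim b$ be distinct, and let $t_1,\dots,t_s\in\{a,b\}^n$ be distinct. Then $\mathrm{Aut}(J_s,\bar t)$ has odd order.*

*Proof.* Let $g$ fix $\bar t$, and take the terms $\Phi_i$ of Lemma 14. Suppose that $\Phi_i\equiv x_j$ with $j\ne i$. Choose a position where $t_i$ and $t_j$ differ, say with entries $a$ and $b$ respectively.

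In $\Phi_i$, substitute $x$ for the arguments whose entry at this position is $b$, and $y$ for the others. This gives a term $\theta(x,y)\equiv x$ with $\theta(b,a)=a=\theta(a,a)$, contrary to Corollary 7(a).

So $\Phi_i\equiv x_i$ for every $i$. By Corollary 7(b), $g$ has odd order. This holds for every $g$ in the group. ∎

Let $L$ be the group of idempotent term operations $\Phi(x,y)\equiv x$, under composition in $x$. It has odd order by Corollary 7. For distinct $a\sim b$, put
$$U_a=\{\Phi(a,b):\Phi\in L\},\qquad U_b=\{\Phi(b,a):\Phi\in L\}.$$
Each set is an orbit of an action of $L$, so each has odd size.

The two sets are disjoint. If $\Phi(a,b)=\Psi(b,a)$, then the term $\theta(x,y)=\Phi^{-1}(\Psi(x,y),x)\equiv x$ satisfies $\theta(b,a)=a=\theta(a,a)$. This again contradicts Corollary 7(a).

Call a subset of a sort of $J$ *definable* if it equals $\{x:w(x)\text{ is odd}\}$ for some one-root gadget. Whole sorts are definable. Gluing gadgets at their roots shows that definable sets are closed under intersection.

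**Lemma 16.** *For some distinct $a\sim b$, the set $U_a\cup U_b$ is definable.*

*Proof.* Some fibre has at least two elements. Otherwise $e$ would be the identity, contrary to the existence of an active node. Choose a definable set $U$ that is minimal subject to containing two distinct elements of one fibre, and call these elements $a,b$.

Let $a'\sim b'$ be any two distinct elements of $U$. By minimality, a gadget has $w(a')w(b')$ odd exactly when $w$ is odd on all of $U$. By Lemmas 12, 15 and 3(b), an automorphism of $J_2$ sends $(a,b)$ to $(a',b')$. Lemma 14 now gives $a'\in U_a\cup U_b$.

To conclude that $U\subseteq U_a\cup U_b$, we show that every $u\in U$ belongs to such a pair. By Lemmas 15, 3(b) and 12, some quotient of $(J_2,(a,b))$ is a gadget with odd counts at $a$ and $b$. Its count at $u$ is therefore odd too. So there is a homomorphism $p:J_2\to J$ with $p(a,b)=u$.

By Lemma 13(a), there are distinct $a',b'\sim u$ with $d(a,a')=a$ and $d(a,b')=b$. Put $u'=d(a,u)$, and let $w$ be the count of a gadget defining $U$. This gadget has a solution in $J_2$ with root $(a,b)$. Lemma 13(b) gives $\pi(a')=\pi(a)$ and $\pi(u)=\pi(u')$. Hence
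$$w(a')\,w(u')=w(u)\,w(a).$$
The right side is odd, so $a'\in U$. Similarly $b'\in U$. At least one of them differs from $u$, as required.

For the reverse inclusion, take a solution $f_b$ of this gadget with root $b$. For $\Phi\in L$, the permutation $f\mapsto\Phi(f,f_b)$ of its solutions shows that $w(\Phi(a,b))=w(a)$. Thus $U_a\subseteq U$, and similarly $U_b\subseteq U$. ∎

**Proof of Theorem 2.** Take $a,b$ from Lemma 16, and put
$$t_1=(a,a),\quad t_2=(a,b),\quad t_3=(b,a),\quad t_4=(b,b).$$
By Lemma 15, both $(J_3,(t_1,t_2,t_3))$ and $(J_4,(t_1,t_2,t_3,t_4))$ have automorphism groups of odd order. They have different sizes, so they are not isomorphic.

By Lemmas 3(b) and 12, some two-root gadget gives different parities to $w(t_1)w(t_2)w(t_3)$ and $w(t_1)w(t_2)w(t_3)w(t_4)$. Therefore
$$w(a,a),\ w(a,b),\ w(b,a)\text{ are odd},\qquad w(b,b)\text{ is even}.$$

Choose solutions $f_{aa}$ and $f_{ba}$ with the indicated roots. For $\Phi\in L$, the map
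$$f\mapsto\Phi(\Phi^{-1}(f,f_{aa}),f_{ba})$$
permutes the solutions. It acts on root values by a permutation that sends $(a,y)$ to $(\Phi(a,b),y)$ for every $y$. So $w(\cdot,y)$ is constant on $U_a$. Interchanging $f_{aa}$ and $f_{ba}$ shows that it is constant on $U_b$. Using a solution with root $(a,b)$ gives the same conclusions for the second argument.

Consequently, on $(U_a\cup U_b)^2$, the count $w$ is even exactly on $U_b\times U_b$.

Given a graph with vertex set $V$, attach the gadget of Lemma 16 to each vertex and the two-root gadget to each edge. Modulo 2, the number of solutions of this instance over $J$ is
$$\sum_{I\subseteq V\text{ independent}}|U_b|^{|I|}\,|U_a|^{|V|-|I|}.$$
Every summand is odd, so this is the parity of the number of independent sets. Computing that parity is ⊕P-complete [16, 7]. Hence $\oplus\mathrm{CSP}(J)$ is ⊕P-hard, and so is $\oplus\mathrm{CSP}(H)$. This proves Theorem 2, and with it Theorem 1. ∎
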